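# Chern–Simons categories are Drinfeld centers of derived fusion categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** A modular tensor category is usually not the Drinfeld center of a fusion category. It becomes a center if one allows monoidal categories enriched in that same modular category, or if one adjoins formal objects to the Morita 3-category. We show that for Chern–Simons theory, enrichment in $\mathbb Z/2$-graded chain complexes suffices. For every simple Lie algebra and every positive integer level, the associated modular category is the Drinfeld center of a rigid, smooth, proper, fully dualizable $\mathbb Z/2$-graded dg monoidal category. The same holds throughout the subgroup of the Witt group generated by these categories, their Galois conjugates and the pointed categories. This subgroup has infinite rank, and it vanishes in the corresponding derived Morita category.

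## 1. Introduction

### The problem and previous results

A fully extended three-dimensional topological field theory assigns to a point a fully dualizable object, whose Drinfeld center is the category of line operators. For Chern–Simons theory, the line operators form the modular category $\mathcal V(\mathfrak g,k)$. Finding the object assigned to the point is a long-standing problem [FHLT].

A nondegenerate braided fusion category is the center of a fusion category exactly when its class in the Witt group $\mathcal W$ vanishes [DMNO]. The classes $[\mathcal V(\mathfrak g,k)]$ generate a subgroup of infinite rank [DNO]. Three ways around this obstruction have been developed.

* **Enrichment.** Morrison and Penneys [MP] introduced monoidal categories enriched in a braided category. Kong and Zheng [KZ] showed that every modular category $\mathcal V$ is the center of a monoidal category enriched in $\mathcal V$ itself.
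* **Formal enlargement.** Freed, Scheimbauer and Teleman [FST] fully extend all Reshetikhin–Turaev theories by adjoining the missing objects to the 3-category of fusion categories. The new objects have no nonzero topological boundary theories.
* **Analysis.** There are analytic candidates for tori [FHLT], and Henriques [He] constructs categories with the expected center from based loop groups. Scheimbauer and Van Dyke [SV] give a conditional reduction of pointed Witt classes to their central charges in an analytic setting.

The obstruction survives the usual algebraic enlargements. Allowing super vector spaces kills only a subgroup $\mathbb Z/16\subset\mathcal W$ [DNO]. Allowing non-semisimple finite tensor categories kills nothing [OU, Theorem 5.20]. Freed and Teleman [FT] prove that a nonzero topological boundary theory forces Witt triviality, for suitable targets containing fusion categories as a full subcategory. Brochier, Jordan, Safronov and Snyder [BJSS] asked how $\mathcal W$ compares with the Picard group of the higher Morita category.

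### Results

Let $\mathbb K=\mathbb C[u^{\pm1}]$ with $\deg u=2$, so that $\mathbb K$-modules are $\mathbb Z/2$-graded complexes. Let $\mathcal S$ be the symmetric monoidal $(\infty,2)$-category of presentable stable $\mathbb K$-linear categories and colimit-preserving $\mathbb K$-linear functors. Write $\mathrm{Alg}_n(\mathcal S)$ for its higher Morita categories [JFS].

For an ordinary $\mathbb C$-linear category $\mathcal A$, let $\mathcal A_{\mathbb K}\in\mathcal S$ be the derived category of modules over $\mathcal A\otimes\mathbb K$. If $\mathcal A$ is fusion, this is the derived category of $\mathbb Z/2$-graded complexes in $\operatorname{Ind}\mathcal A$.

A *derived fusion category* is a monoidal category in $\mathcal S$ that is rigid, smooth, proper and separable. These terms are defined in §2. We do not require the unit to be simple.

Let $\mathcal W_{CS}\subset\mathcal W$ be the subgroup generated by all $\mathcal V(\mathfrak g,k)$, their Galois conjugates, and all nondegenerate pointed categories.

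**Theorem A.** *Let $\mathcal V$ be a nondegenerate braided fusion category over $\mathbb C$ with $[\mathcal V]\in\mathcal W_{CS}$. There is a derived fusion category $\mathcal C$ such that:*

1. *$Z(\mathcal C)\simeq\mathcal V_{\mathbb K}$ as $E_2$-monoidal categories.*
2. *$\mathcal C$ is fully dualizable in $\mathrm{Alg}_1(\mathcal S)$, and its regular module is a fully dualizable 1-morphism.*
3. *$\mathcal C$ is an invertible 1-morphism from $\mathcal V_{\mathbb K}$ to the unit of $\mathrm{Alg}_2(\mathcal S)$.*

*In particular, the homomorphism $\mathcal W\to\operatorname{Pic}(\mathrm{Alg}_2(\mathcal S))$ vanishes on $\mathcal W_{CS}$.*

By the cobordism hypothesis [Lu], $\mathcal C$ defines a fully extended framed theory with line operators $\mathcal V_{\mathbb K}$ and a nonzero topological boundary theory. This applies, for example, to $SU(2)_k$ and to the Fibonacci category. It does not contradict [FT], because $\mathcal C$ need not be semisimple.

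The main step is an explicit construction. Let $P$ be the weight lattice, with long roots of squared length 2, and let $Q^\vee\subset P$ be the coroot lattice. Put $\ell=k+h^\vee$. Let $\mathcal T(\mathfrak g,k)$ be the nondegenerate pointed braided category with group $P/\ell Q^\vee$ and quadratic form $q(\mu)=\exp(-\pi i(\mu,\mu)/\ell)$.

**Theorem B.** *Let $k\ge0$ and $(\mathfrak g,k)\ne(E_8,0)$. Let $\mathcal B$ be the 2-periodic ind-completed bounded derived category of the quantum Borel subalgebra. Then the base change*
$$\mathcal C(\mathfrak g,k)=\mathcal V(\mathfrak g,k)_{\mathbb K}\otimes_{\mathrm{Tilt}_{\mathbb K}}\mathcal B$$
*along the semisimplification of tilting modules is a derived fusion category. It satisfies (1)–(3) for $\mathcal V(\mathfrak g,k)\boxtimes\mathcal T(\mathfrak g,k)$.*

This is a derived form of the transport of enrichment in [MP, §A.1]. At level zero $\mathcal V(\mathfrak g,0)=\mathrm{Vec}$, and those cases will remove the pointed factor.

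**Scope.** We do not prove Theorem A for all of $\mathcal W$; candidates for classes outside Chern–Simons theory appear in [BCPT]. The proof uses 2-periodicity, so it does not settle the $\mathbb Z$-graded or underived versions. We do not compare closed 3-manifold invariants with those of Reshetikhin and Turaev.

**Borrowed ideas.** The quantum Borel is used as a wall between a group and its torus in [JLSS]. Extending functors from tilting modules to complexes appears in [Os, Gr]. Section 4 adapts Jantzen's translation functors [Ja], and Proposition 2.1 follows the pattern of [DSPS]. Section 5 is modeled on the classical fact that a connected Hopf algebra with a normalized integral is trivial.

## 2. Derived fusion categories

### 2.1 Conventions

We write $\operatorname{Hom}(X,Y)$ for the mapping $\mathbb K$-module and $[X,Y]$ for its homotopy, a vector space over the graded field $\mathbb K$. Elements are taken homogeneous. Equalities of morphisms hold in homotopy categories. The shift $[2]$ is isomorphic to the identity.

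A compactly generated category is *proper* if Homs between compact objects are finite-dimensional. It is *smooth* if its identity functor is a compact endofunctor, and *saturated* if it is both. We use the following facts [TV].

* An object $X$ of a saturated category is compact if and only if $\operatorname{Hom}(Y,X)$ is finite-dimensional for all compact $Y$.
* Tensor products and duals of saturated categories are saturated.
* A compact-preserving functor between saturated categories has both adjoints in $\mathcal S$, and they preserve compact objects.

A monoidal category $\mathcal C$ in $\mathcal S$ is *rigid* if it is compactly generated, its unit is compact, and its compact objects have both duals. Put $\mathcal C^e=\mathcal C\otimes\mathcal C^{\rm mop}$. For rigid $\mathcal C$ we use the following facts [GR, Chapter 1, §9].

* An adjoint in $\mathcal S$ of a module functor is a module functor.
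* A compactly generated module $\mathcal M$ is dualizable over $\mathcal C$, and $\operatorname{Fun}_{\mathcal C}(\mathcal M,\mathcal C)\simeq\mathcal M^\vee$ as a category.
* The product $m:\mathcal C\otimes\mathcal C\to\mathcal C$ has a right adjoint $m^R$ in $\mathcal S$. The object $\Omega=m^R(1)$ is the coevaluation of a self-duality of $\mathcal C$. Thus $\mathcal C$ is smooth if and only if $\Omega$ is compact.

The center $Z(\mathcal C)$ is the $E_2$-category of bimodule endofunctors of $\mathcal C$. Giving an $E_2$-functor $\mathcal A\to Z(\mathcal C)$ is the same as making $\mathcal C$ an $\mathcal A$-module in monoidal categories [HA, §5.3.1].

The forgetful functor $F(Z)=Z(1)$ is monoidal, conservative and colimit-preserving. Each $Z$ has a half-braiding $\sigma^Z_X:X\otimes FZ\to FZ\otimes X$. Our convention is that the braiding $Z\otimes Z'\to Z'\otimes Z$ lifts $\sigma^{Z'}_{FZ}$.

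Since $F$ is precomposition with $m$, its left adjoint $I$ is precomposition with $m^R$:
$$I(X)=a_X\circ m^R,\qquad a_X(Y\boxtimes Y')=Y\otimes X\otimes Y'.\tag{1}$$
In particular $FI(1)=m\Omega$. The functor $I$ takes compact generators to compact generators. By adjunction, $I(FZ\otimes X)\simeq Z\otimes I(X)$ for dualizable $Z$.

We call $\mathcal C$ *separable* if the counit $I(1)=mm^R\to1$ has a section in $Z(\mathcal C)$. This is automatic when $Z(\mathcal C)\simeq\mathcal V_{\mathbb K}$ with $\mathcal V$ fusion, since the counit is nonzero and every nonzero map to the unit then splits.

### 2.2 Full dualizability

**Proposition 2.1.** *Derived fusion categories, saturated bimodules, compact-preserving bimodule functors and natural transformations form a symmetric monoidal subcategory of $\mathrm{Alg}_1(\mathcal S)$. In it, all objects have duals and all 1- and 2-morphisms have both adjoints.*

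*Proof.* Closure under tensor product is clear. For composition, let $\mathcal M,\mathcal N$ be saturated right and left modules over a derived fusion category $\mathcal C$. Applying $(\mathcal M\otimes\mathcal N)\otimes_{\mathcal C^e}-$ to $m\dashv m^R$ gives an adjunction $r\dashv r^R$ in $\mathcal S$, where
$$r:\mathcal M\otimes\mathcal N\to\mathcal M\otimes_{\mathcal C}\mathcal N.$$
So $r$ preserves compact objects. This much uses only rigidity of $\mathcal C$.

By separability, the identity is a retract of $rr^R$. Hence the objects $rx$ with $x$ compact generate the target. The monad $r^Rr$ is the action of the dualizable object $\Omega$, so it preserves compact objects. This proves that the target is proper.

The identity of $\mathcal M\otimes\mathcal N$ lies in the thick subcategory generated by the functors $\operatorname{Hom}(x,-)\otimes y$ with $x,y$ compact. So $rr^R$, and hence the identity, lies in the thick subcategory generated by the functors $\operatorname{Hom}(rx,-)\otimes ry$. This proves smoothness. The description of generators also shows that relative tensor products of compact-preserving functors preserve compact objects.

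The dual of $\mathcal C$ is $\mathcal C^{\rm mop}$, with regular bimodules as evaluation and coevaluation. Adjoints of 2-morphisms exist by §2.1.

Finally, let $\mathcal M$ be a saturated $(\mathcal C,\mathcal C')$-bimodule. One adjoint is the saturated bimodule $\operatorname{Fun}_{\mathcal C}(\mathcal M,\mathcal C)$. It is compactly generated by the internal Homs $\underline{\operatorname{Hom}}(x,-)$ with $x$ compact. We check that the counit and unit preserve compact objects.

The counit sends compact generators to objects $\underline{\operatorname{Hom}}(x,y)$. These are compact because $\operatorname{Hom}(c,\underline{\operatorname{Hom}}(x,y))=\operatorname{Hom}(cx,y)$ is finite-dimensional for compact $c$.

The unit lands in the saturated category $\operatorname{Fun}_{\mathcal C}(\mathcal M,\mathcal C)\otimes_{\mathcal C}\mathcal M=\operatorname{Fun}_{\mathcal C}(\mathcal M,\mathcal M)$. It sends a compact $c'$ to the functor $-\cdot c'$. This is compact because
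$$\operatorname{Hom}\big(\underline{\operatorname{Hom}}(x,-)\,y,\ -\cdot c'\big)=\operatorname{Hom}(y,xc')$$
is finite-dimensional. The other adjoint is treated symmetrically. ∎

### 2.3 Invertibility

A rigid $\mathcal C$ with an $E_2$-functor $\mathcal A\to Z(\mathcal C)$ is a 1-morphism from $\mathcal A$ to the unit of $\mathrm{Alg}_2(\mathcal S)$. Its right adjoint is $\mathcal C^{\rm mop}$. Put $\mathcal C^!=\operatorname{Fun}_{\mathcal C^e}(\mathcal C,\mathcal C^e)$. By [BJSS, Theorem 2.26 and its proof], the unit of this adjunction is invertible if and only if
$$\mathcal A\to Z(\mathcal C)\qquad\text{and}\qquad \mathcal C\otimes_{\mathcal A}\mathcal C^!\to\mathcal C^e\tag{2}$$
are equivalences. The counit is invertible if and only if $\mathcal C^{\rm mop}\otimes_{\mathcal A}\mathcal C\to\operatorname{End}(\mathcal C)$ and $\mathcal C^\vee\otimes_{\mathcal C^{\rm mop}\otimes_{\mathcal A}\mathcal C}\mathcal C\to\mathrm{Mod}_{\mathbb K}$ are equivalences.

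Call a nondegenerate braided fusion category $\mathcal V$ *trivializable* if some derived fusion category is an invertible 1-morphism from $\mathcal V_{\mathbb K}$ to the unit. By (2) and Proposition 2.1, such a derived fusion category satisfies all three conclusions of Theorem A.

The functor $(-)_{\mathbb K}$ commutes with relative tensor products and module functor categories of finite semisimple modules over multifusion categories. Indeed, in both settings these are categories of modules over the same separable algebras. The four conditions above hold for an ordinary fusion category over its center [BJSS, §4]. So centers of fusion categories are trivializable.

Since $\mathcal V\boxtimes\mathcal V^{\rm rev}\simeq Z(\mathcal V)$, it follows that every $\mathcal V_{\mathbb K}$ is invertible in $\mathrm{Alg}_2(\mathcal S)$.

**Lemma 2.2.** *Trivializability depends only on the Witt class. The trivializable classes form a Galois-stable subgroup of $\mathcal W$.*

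*Proof.* Products of trivializable categories are trivializable. Galois stability follows by transport of structure along automorphisms of $\mathbb C$.

Suppose $\mathcal C$ trivializes $\mathcal V\boxtimes\mathcal V'$ and $\mathcal C'$ trivializes $\mathcal V'$. Composition gives an invertible 1-morphism $\mathcal C'^{\rm mop}\otimes_{\mathcal V'_{\mathbb K}}\mathcal C$ from $\mathcal V_{\mathbb K}$ to the unit. It is saturated by Proposition 2.1. It is rigid because $r$ is monoidal, preserves compact objects and has generating image. It is separable because its center is $\mathcal V_{\mathbb K}$. So $\mathcal V$ is trivializable.

Since centers are trivializable, this cancellation property gives both Witt invariance and closure under inverses. ∎

**Lemma 2.3.** *Let $\mathcal C$ be rigid, with an $E_2$-equivalence $\mathcal V_{\mathbb K}\simeq Z(\mathcal C)$ for a nondegenerate braided fusion category $\mathcal V$. Suppose $1\boxtimes1$ is a retract of $(FI\otimes FI)(m^RX)$ for some $X$. Then $\mathcal C$ is smooth and is an invertible 1-morphism from $\mathcal V_{\mathbb K}$ to the unit.*

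*Proof.* Put $\mathcal J=\mathcal C\otimes_{Z(\mathcal C)}\mathcal C^!$, and let $\varphi:\mathcal J\to\mathcal C^e$ be evaluation. This is a $\mathcal C^e$-bimodule functor. We first show that it is an equivalence.

The equivalence $Z(\mathcal C)\simeq\mathcal C^!\otimes_{\mathcal C^e}\mathcal C$ induces $\mathcal J\simeq\mathcal J\otimes_{\mathcal C^e}\mathcal J$. By the triangle identities, both $\varphi\otimes\mathrm{id}$ and $\mathrm{id}\otimes\varphi$ are inverse to it. In particular, there is a natural isomorphism
$$\varphi(x)\cdot y\simeq x\cdot\varphi(y)\qquad(x,y\in\mathcal J).\tag{3}$$

We have $m^RX=\varphi(X\otimes m^R)$. By (1), $FI\otimes FI$ is the action of an object of $\mathcal C^e\otimes(\mathcal C^e)^{\rm mop}$ on $\mathcal C^e$, so it preserves the essential image of $\varphi$. Thus some $d=\varphi(j)$ has an idempotent $a$ whose image is the unit. By (3), each $y$ is naturally a retract of $j\cdot\varphi(y)$. So $\varphi$, and hence $\varphi\otimes\varphi$, is faithful on homotopy categories.

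The functor $\varphi\otimes\varphi$ sends $j\otimes j$ to $d\otimes d$. The endomorphism $a\otimes1$ lifts to $j\otimes j$ because $\varphi\otimes\mathrm{id}$ is an equivalence. Likewise $1\otimes a$ lifts, and so does their product. By faithfulness, the lift of $a\otimes a$ is idempotent. Splitting it gives $j_1\in\mathcal J$ with $\varphi(j_1)\simeq1$. By (3), the functor $j_1\cdot-$ is inverse to $\varphi$.

The object $m^R\in\mathcal C^!$ is compact, since $\operatorname{Hom}(m^R,\Psi)=\operatorname{Hom}(1\boxtimes1,\Psi(1))$. As $Z(\mathcal C)$ is rigid, $\mathcal C\otimes\mathcal C^!\to\mathcal J$ preserves compact objects. So $\Omega=\varphi(1\otimes m^R)$ is compact, and $\mathcal C$ is smooth.

Both functors in (2) are now equivalences. So the 1-morphisms $f=\mathcal C$ and $g=\mathcal C^{\rm mop}$ satisfy $gf=\mathrm{id}$ in the homotopy 1-category of $\mathrm{Alg}_2(\mathcal S)$. Then $fg=\operatorname{tr}(fg)=\operatorname{tr}(gf)=\dim\mathcal V_{\mathbb K}$. This is invertible because $\mathcal V_{\mathbb K}$ is. Hence $f$ is invertible. ∎

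## 3. The construction

Fix $(\mathfrak g,k)$ as in Theorem B. Put
$$\mathcal V=\mathcal V(\mathfrak g,k),\qquad L=\ell Q^\vee,\qquad A=P/L,\qquad \xi^x=\exp(\pi ix/\ell).$$
The affine Weyl group $\widehat W=W\ltimes L$ acts on $P$ by $w\cdot\mu=w(\mu+\rho)-\rho$, and $|w|$ denotes length. A weight is *regular* if its stabilizer is trivial, and *singular* otherwise. The weight $0$ is regular.

Define $\omega_\mu:\mathbb C[P]\to\mathbb C$ by $e^\nu\mapsto\xi^{2(\nu,\mu+\rho)}$. Then $\omega_\mu=\omega_{\mu'}$ exactly when $\mu-\mu'\in L$. The two agree on $\mathbb C[P]^W$ exactly when $\mu'\in\widehat W\cdot\mu$.

Let $\operatorname{Rep}G$ be the category of finite-dimensional $P$-graded modules over Lusztig's divided-power quantum group. Here $K_i$ acts in weight $\mu$ by $\xi^{(\alpha_i,\mu)}$, and $\Delta E_i=E_i\otimes K_i+1\otimes E_i$. Let $\operatorname{Rep}B$ be the analogous category for the Borel subalgebra containing the $E_i^{(n)}$. Both are pivotal via $K_{2\rho}$. Every $B$-module is filtered by one-dimensional modules $e^\mu$, one for each of its weights.

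We use two results about quantum groups.

**(Q1)** [AP; Sa; BK, §3.3] Tilting modules form a ribbon subcategory $\mathrm{Tilt}\subset\operatorname{Rep}G$ with no higher Ext groups between its objects. There is one indecomposable tilting module for each dominant highest weight, and their characters form a basis of $\mathbb C[P]^W$. Semisimplification is an essentially surjective ribbon functor from $\mathrm{Tilt}$ to the modular category $\mathcal V$. By the formula for the $S$-matrix, the kernel of $\mathbb C[P]^W\to K_0(\mathcal V)\otimes\mathbb C$ is the common kernel of the $\omega_\mu$ with $\mu$ regular.

**(Q2)** Restriction $D^b(\operatorname{Rep}G)\to D^b(\operatorname{Rep}B)$ is fully faithful. This follows from the tensor identity and Kempf vanishing for the trivial weight, which holds at every root of unity [RH].

The first leg of the $R$-matrix lies in the Borel subalgebra. It therefore gives each tilting module $V$ a half-braiding $X\otimes V\to V\otimes X$ for $X\in\operatorname{Rep}B$. Each $e^\nu$ has the half-braiding
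$$x\otimes1\mapsto\xi^{-(\operatorname{wt}x,\nu)}\,1\otimes x,$$
which is $B$-linear by the formula for $\Delta$. The $R$-matrix acts on $e^\nu\otimes V$ by $\xi^{(\nu,\operatorname{wt})}$, so $V$ and $e^\nu$ have trivial double braiding. We obtain a braided functor
$$\mathrm{Tilt}\otimes\mathrm{Vec}_P\to Z(\operatorname{Rep}B),$$
where $\mathrm{Vec}_P$ has braiding $\xi^{-(\mu,\nu)}$.

Thus $\operatorname{Rep}B$ is a module over $\mathrm{Tilt}\otimes\mathrm{Vec}_P$ in monoidal categories. Apply the symmetric monoidal functor $(-)_{\mathbb K}$ and divide by the ideal generated by bounded acyclic complexes. This makes
$$\mathcal B=\operatorname{Ind}D^b(\operatorname{Rep}B)\otimes_{\mathbb C}\mathbb K$$
a module over $(\mathrm{Tilt}\otimes\mathrm{Vec}_P)_{\mathbb K}$ in monoidal categories.

Base change gives the monoidal category $\mathcal C=\mathcal V_{\mathbb K}\otimes_{\mathrm{Tilt}_{\mathbb K}}\mathcal B$, a monoidal functor $\mathcal B\to\mathcal C$, and a compatible $E_2$-functor
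$$(\mathcal V\otimes\mathrm{Vec}_P)_{\mathbb K}\to\mathcal Z:=Z(\mathcal C).\tag{4}$$
We keep the names $V$ and $e^\mu$ for the images of these objects in $\mathcal Z$ and $\mathcal C$. From now on $V$ always denotes a tilting module.

**Lemma 3.1.** *The category $\mathcal C$ is rigid and compactly generated by the $e^\mu$, and $\operatorname{End}_{\mathcal C}(1)=\mathbb K$.*

*Proof.* By (Q1) and (Q2), $\mathrm{Tilt}_{\mathbb K}\to\mathcal B$ is fully faithful. It preserves compact objects, so its right adjoint lies in $\mathcal S$ and is $\mathrm{Tilt}_{\mathbb K}$-linear. Base change of this adjunction shows that $\mathcal V_{\mathbb K}\to\mathcal C$ is fully faithful and preserves compact objects. So $1$ is compact with endomorphisms $\mathbb K$.

Since $\mathrm{Tilt}\to\mathcal V$ is essentially surjective, the image of $\mathcal B$ generates $\mathcal C$. Hence the invertible objects $e^\mu$ are compact generators, and $\mathcal C$ is rigid. ∎

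In the next lemma, $\nu$ runs through the weights of $V$ with multiplicity. Compare [Ja, II.7.7].

**Lemma 3.2.**

(a) *Let $w\in\widehat W$, and let $s$ be a simple reflection of $\widehat W$. There are a singular $\eta$ and a $V$ such that exactly two of the weights $\eta+\nu$ lie in $\widehat W\cdot0$, namely $w\cdot0$ and $ws\cdot0$.*

(b) *Let $\mu$ be regular. There are $w$ and $V$ such that exactly one of the weights $w\cdot0+\nu$ lies in $\widehat W\cdot\mu$, namely $\mu$.*

*Proof.* Let $x,y\in P$ lie in a common closed alcove. Reflecting a point in a wall that strictly separates it from $x$ brings it closer to $x$. So the points of $\widehat W\cdot y$ nearest to $x$ are those of $\operatorname{Stab}(x)\cdot y$.

Take $V$ indecomposable with extremal weight $y-x$. Its weights have length at most $|y-x|$. Equality holds only for the $W$-conjugates of $y-x$, which have multiplicity one. Hence the weights $x+\nu$ in $\widehat W\cdot y$ are the points of $\operatorname{Stab}(x)\cdot y$, each occurring once.

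For (b), take $y=\mu$ and let $x=w\cdot0$ lie in the same alcove. For (a), take $y=w\cdot0$ and let $x=\eta$ lie in the interior of the face separating the alcoves of $w\cdot0$ and $ws\cdot0$.

Such an $\eta\in P$ exists if $\ell=\sum_{i\ne s}n_ia_i^\vee$ for some integers $n_i>0$, where the $a_i^\vee$ are the affine comarks. Since $\ell=k+\sum_i a_i^\vee$, this is possible whenever a node other than $s$ has comark 1. The only other case is the affine node of $E_8$. There $k+1\ge2$, and the comarks 2 and 3 suffice. ∎

## 4. Blocks of the center

### 4.1 Loop operators

For $Y=V$ or $Y=e^\nu$, and $Z\in\mathcal Z$, let $z_Y:Z\to Z$ be the right partial trace of the double braiding on $Z\otimes Y$. We use the pivotal structure of $\operatorname{Rep}B$ for the trace. Write the double braiding on $Z\otimes e^\nu$ as $t_\nu\otimes\mathrm{id}$, so that
$$z_{e^\nu}=\xi^{2(\nu,\rho)}t_\nu.$$

These operators are natural in $Z$ and commute with shifts. They satisfy $t_\mu t_\nu=t_{\mu+\nu}$, and $V\mapsto z_V$ is a ring homomorphism on $K_0(\mathcal V)$. Tensoring $Z$ with $V$ does not change $t_\nu$. Tensoring $Z$ with $e^\mu$ multiplies $t_\nu$ by $\xi^{-2(\mu,\nu)}$ and does not change $z_V$.

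Put
$$H=[I(1),I(1)]\cong[1,m\Omega],$$
and let $\mathrm{ev}:m\Omega\to1$ be the counit. Given $v:1\to FZ$, let $\tilde v:I(1)\to Z$ be its adjoint. Define a natural transformation
$$\theta_Y=\sigma^Z_Y\circ(\mathrm{id}_Y\otimes v):Y\to FZ\otimes Y.$$
Then
$$F\tilde v=(\mathrm{id}_{FZ}\otimes\mathrm{ev})\circ m\big((\theta\otimes\mathrm{id})_\Omega\big).\tag{5}$$
Indeed, by (1), $FI(v)$ inserts $v$ between the two factors of $\Omega$. The counit $FIFZ\to FZ$ then applies the identification $Y\otimes FZ\otimes Y'\simeq Z(Y\otimes Y')\simeq FZ\otimes Y\otimes Y'$, followed by $\mathrm{ev}$.

For $X\in\operatorname{Rep}B$, the pivotal evaluation $X\otimes X^*\to1$ is adjoint to a map $X\boxtimes X^*\to\Omega$. Define $\langle X\rangle\in H$ to be the composite $1\to X\otimes X^*\to m\Omega$.

**Lemma 4.1.** *For $Y=V$ or $e^\nu$, the operator $z_Y$ on $I(1)$ is $\langle Y\rangle$. The class $\langle X\rangle$ is additive on short exact sequences in $\operatorname{Rep}B$.*

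*Proof.* By naturality of $\sigma^Y$, the map $\theta_Y$ is $v\otimes\mathrm{id}_Y$ followed by the double braiding. So (5) gives $F\tilde v\circ\langle Y\rangle=F(z_Y)\circ v$. Taking $\tilde v=\mathrm{id}_{I(1)}$ proves the first claim.

Given $0\to X_1\to X\to X_2\to0$, consider the object of $\mathcal C\otimes\mathcal C$ defined by the two-term complex
$$N=\big[X_1\boxtimes X_2^*\longrightarrow(X_1\boxtimes X^*)\oplus(X\boxtimes X_2^*)\big].$$
It has evident chain maps to $X\boxtimes X^*$ and to $\bigoplus_iX_i\boxtimes X_i^*$, and so two maps to $\Omega$.

The object $mN$ is the image in $\mathcal C$ of the $B$-submodule of $X\otimes X^*$ consisting of linear endomorphisms that preserve $X_1$. The quantum trace of such an endomorphism is the sum of its quantum traces on $X_1$ and $X_2$. So the two maps $N\to\Omega$ have the same adjoint $mN\to1$, and they agree. Apply $m$ and precompose with the identity endomorphism $1\to mN$. This gives $\langle X\rangle=\langle X_1\rangle+\langle X_2\rangle$. ∎

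### 4.2 The decomposition

By Lemma 4.1, the homomorphism $\mathbb C[P]\to H$, $e^\nu\mapsto z_{e^\nu}$, sends $\operatorname{ch}V$ to $z_V$. It therefore kills the ideal generated by the kernel in (Q1).

For regular $\mu$, the point $\omega_\mu$ has trivial stabilizer in $W$. So $\operatorname{Spec}\mathbb C[P]\to\operatorname{Spec}\mathbb C[P]^W$ is étale there. The homomorphism thus factors through the algebra of functions on the finite set of these points. This gives a decomposition
$$I(1)=\bigoplus_{\mu\in A}I_\mu,\qquad I_\mu=0\text{ for singular }\mu.$$
On $I_\mu$ we have $t_\nu=\xi^{2(\nu,\mu)}$ and $z_V=\omega_\mu(\operatorname{ch}V)$. The projection onto $I_0$ is
$$p=\frac1{|A|}\sum_{\nu\in A}t_\nu\in H.$$

For $\mu\in P$, put $M_\mu=e^\mu\otimes I_\mu$. The loop operators act on $M_\mu$ by the character
$$\chi_\mu:\qquad t_\nu\mapsto1,\qquad z_V\mapsto\omega_\mu(\operatorname{ch}V).$$
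We have $\chi_\mu=\chi_{\mu'}$ exactly when $\mu'\in\widehat W\cdot\mu$. The unit of $\mathcal Z$ has character $\chi_0$.

The object $I(e^\mu)=e^\mu\otimes I(1)$ is the sum of $M_\mu$ and objects on which $t$ acts by nontrivial characters of $P$. Likewise, $I(V\otimes e^\mu)$ is the sum of $V\otimes M_\mu$ and objects on which $t$ acts by nontrivial characters.

The objects $e^\mu\otimes I_\nu$ compactly generate $\mathcal Z$. Generators with different characters have no morphisms of any degree between them. So $\mathcal Z$ is a finite product of blocks, one for each character that occurs. Let $\mathrm{pr}_\lambda$ be the projection to the block of $\chi_\lambda$. Then
$$\mathrm{pr}_\lambda I(e^\mu)=\begin{cases}M_\mu&\mu\in\widehat W\cdot\lambda,\\0&\text{otherwise,}\end{cases}\qquad \mathrm{pr}_\lambda I(V\otimes e^\mu)=\mathrm{pr}_\lambda(V\otimes M_\mu).\tag{6}$$

### 4.3 Wall crossing

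Let $\Psi$ be an exact functor, of either variance, from the compact objects of $\mathcal C$ to a $\mathbb K$-linear stable category. Call $\Psi$ *principal* if

* $\Psi(e^\mu)=0$ for all $\mu\notin\widehat W\cdot0$, and
* $\Psi(V\otimes e^\eta)=0$ for all $V$ and all singular $\eta$.

By (6), $\mathrm{pr}_0I$ is principal. By adjunction, so are $\operatorname{Hom}(-,1)$ and $\operatorname{Hom}(-,FM_0)$.

**Lemma 4.2.**

(a) *If $\Psi$ is principal, then $\Psi(e^{w\cdot0})\simeq\Psi(1)[|w|]$ for all $w\in\widehat W$.*

(b) *The category $\mathcal C$ is proper.*

(c) *If $\operatorname{Hom}(-,X)$ is principal, then $X$ is a direct sum of shifts of $1$.*

*Proof.* (a) Choose $\eta$ and $V$ as in Lemma 3.2(a). The object $\Psi(V\otimes e^\eta)$ is zero, and it has a finite filtration whose only possibly nonzero pieces are $\Psi(e^{w\cdot0})$ and $\Psi(e^{ws\cdot0})$. These two pieces therefore differ by a shift $[\pm1]$. Now induct on $|w|$, using 2-periodicity.

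(b) By (a) and Lemma 3.1, $\operatorname{Hom}(e^\mu,e^\nu)=\operatorname{Hom}(e^{\mu-\nu},1)$ has dimension at most one.

(c) Let $X'$ be the cone of $\operatorname{Hom}(1,X)\otimes1\to X$. Then $\operatorname{Hom}(-,X')$ is principal and vanishes on $1$. By (a) it vanishes on every $e^\mu$, so $X'=0$. ∎

Let $\iota:\mathrm{Mod}_{\mathbb K}\to\mathcal C$ be the unit functor, which is fully faithful. Since $\mathcal C$ is proper, $\iota$ has a left adjoint $\Gamma$, given on compact objects by $\Gamma(X)=\operatorname{Hom}(X,1)^\vee$. Put $\Pi=\iota\Gamma$, with unit $\kappa:\mathrm{id}\to\Pi$.

For $Y\in\operatorname{Rep}B$, taking right adjoints in $m\circ(-\boxtimes Y)=-\otimes Y$ gives $(\mathrm{id}\otimes\operatorname{Hom}(Y,-))(m^RX)\simeq X\otimes Y^*$. Hence
$$\operatorname{Hom}\big(Y,(\Gamma\otimes\mathrm{id})(m^RX)\big)\simeq\Gamma(X\otimes Y^*).\tag{7}$$

## 5. The key step

**Proposition 5.1.** *The counit $I(1)\to1$ restricts to an equivalence $M_0\simeq1$.*

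*Proof.* Let $\varepsilon:H\to[1,1]=\mathbb K$ be composition with $\mathrm{ev}$. Since each $t_\nu$ is natural and acts trivially on the unit, $\varepsilon(p)=1$.

A natural transformation $x\in[\mathrm{id}_{\mathcal C},\mathrm{id}_{\mathcal C}]$ induces an endomorphism $\bar x=m((x\otimes\mathrm{id})_\Omega)$ of $m\Omega$. It acts on $H$ by $xh=\bar x\circ h$. Let $\mathfrak n$ be the ideal of those $x$ whose components at all the $e^\mu$ vanish.

**Step 1. Each $h\in H$ is killed by a power of $\mathfrak n$.**

Write $\Omega$ as a filtered colimit of compact objects. Since $1$ is compact, $h$ factors through $m\Omega_0$ for some compact $\Omega_0\to\Omega$. The object $\Omega_0$ is built from the objects $e^\mu\boxtimes e^\nu$ by finitely many shifts, cones and retracts. On each $e^\mu\boxtimes e^\nu$, the map $x\otimes\mathrm{id}$ vanishes for $x\in\mathfrak n$. If $\mathfrak n^a$ and $\mathfrak n^b$ vanish on two terms of an exact triangle, then $\mathfrak n^{a+b}$ vanishes on the third. So a power of $\mathfrak n$ vanishes on $\Omega_0$, and it kills $h$.

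**Step 2. The subspace $\mathfrak nH$ is stable under each $t_\nu$, and hence under $p$.**

Write $e=e^\nu$. Define $x^e$ by $\mathrm{id}_e\otimes x^e_Y=x_{e\otimes Y}$. This conjugation is a bijection of $\mathfrak n$.

The half-braiding $\sigma^{I(1)}_e$ is obtained by applying $m$ to the isomorphism $(e\boxtimes1)\otimes\Omega\simeq m^R(e)\simeq\Omega\otimes(1\boxtimes e)$. Naturality of $x\otimes\mathrm{id}$ with respect to this isomorphism gives
$$\sigma_e^{I(1)}\circ(\mathrm{id}_e\otimes\overline{x^e})=(\bar x\otimes\mathrm{id}_e)\circ\sigma_e^{I(1)}.$$
The other half $\sigma^e_{m\Omega}$ of the double braiding is natural in $m\Omega$. Therefore $F(t_\nu)\circ\overline{x^e}=\bar x\circ F(t_\nu)$, which proves the claim.

**Step 3. If $\varepsilon(\mathfrak nh)=0$, then $ph=\varepsilon(h)p$.**

Apply (5) to the projection $\tilde v:I(1)\to M_0$. Since $t_\mu=1$ on $M_0$, we have $\theta_{e^\mu}=v\otimes\mathrm{id}$. So for every $f\in[FM_0,1]$, the natural transformation
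$$x=(f\otimes\mathrm{id})\circ\theta-(f\circ v)\,\mathrm{id}$$
lies in $\mathfrak n$. By (5),
$$f\circ F\tilde v\circ h=\varepsilon(xh)+(f\circ v)\,\varepsilon(h)=(f\circ v)\,\varepsilon(h).$$
By Lemma 4.2(c), $FM_0$ is a sum of shifts of $1$. So the maps $f$ separate the elements of $[1,FM_0]$. Hence $F\tilde v\circ h=\varepsilon(h)v$, which says that $ph=\varepsilon(h)p$.

**Step 4. The idempotent $p$ does not lie in $\mathfrak nH$.**

Composition with $m((\kappa\otimes\mathrm{id})_\Omega)$ defines a map
$$\tau:H\to[1,(\Gamma\otimes\mathrm{id})\Omega]\cong\mathbb K.$$
The last isomorphism is (7) with $X=Y=1$. It is induced by the unit $1\boxtimes1\to\Omega$, so $\tau\langle1\rangle=1$.

For $x\in\mathfrak n$, the interchange law gives $\kappa\circ x=(x\Pi)\circ\kappa$. A natural transformation of functors in $\mathcal S$ out of $\mathrm{Mod}_{\mathbb K}$ is determined by its value at $\mathbb K$. Since $x_1=0$, we get $x\iota=0$, and so $x\Pi=0$. Thus $\tau(\mathfrak nH)=0$.

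We now compute $\tau(p)$. If $\operatorname{Hom}(X,1)=0$, then $\Pi X=0$, and $\tau\langle X\rangle=0$ by naturality of $\kappa$. Hence $\tau\langle e^\mu\rangle=0$ for $\mu\notin\widehat W\cdot0$, and $\tau\langle V\otimes e^\eta\rangle=0$ for singular $\eta$. Additivity and Lemma 3.2(a) now give
$$\tau\langle e^{w\cdot0}\rangle=(-1)^{|w|}.$$
The weights $w\cdot0$ with $w\in W$ represent $\widehat W\cdot0$ modulo $L$ without repetition. Since $t_\nu=\xi^{-2(\nu,\rho)}\langle e^\nu\rangle$, the Weyl denominator formula yields
$$\tau(p)=\frac1{|A|}\sum_{w\in W}(-1)^{|w|}\xi^{-2(w\rho-\rho,\rho)}=\frac1{|A|}\prod_{\alpha>0}\Big(1-\exp\frac{2\pi i(\alpha,\rho)}{\ell}\Big).$$
This is nonzero because $0<(\alpha,\rho)\le h^\vee-1<\ell$.

**Step 5. Conclusion.**

Suppose $\varepsilon(\mathfrak nh)\ne0$ for some $h$. By Step 1, there is a largest $n\ge1$ such that $\varepsilon(h')\ne0$ for some $h'=x_1\cdots x_nh$ with $x_i\in\mathfrak n$. Then $\varepsilon(\mathfrak nh')=0$, so $ph'=\varepsilon(h')p$ by Step 3. By Step 2, $p\in\mathfrak nH$. This contradicts Step 4.

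So Step 3 applies to every $h$, and $[1,FM_0]=pH=\mathbb Kp$. The object $FM_0$ is a sum of shifts of $1$, and $\varepsilon(p)=1$. Hence $FM_0\to1$ is an equivalence. Since $F$ is conservative, so is $M_0\to1$. ∎

## 6. Proof of Theorem B

### 6.1 Generators of the center

By Proposition 5.1, the unit of $\mathcal Z$ is compact, and
$$\operatorname{End}_{\mathcal Z}(1)=\operatorname{Hom}(I(1),1)=\mathbb K.$$
Lemma 4.2(a), applied to $\mathrm{pr}_0I$, gives $M_{w\cdot0}\simeq1[|w|]$. So the block of $\chi_0$ is $\mathrm{Mod}_{\mathbb K}$.

Translations have even length. Hence
$$e^\gamma\simeq e^\gamma\otimes M_0=M_\gamma\simeq1\quad\text{in }\mathcal Z,\qquad\text{for }\gamma\in L.$$
If $\mu-\nu\notin L$, then $t$ acts differently on $e^\mu$ and $e^\nu$, so $\operatorname{Hom}_{\mathcal Z}(e^\mu,e^\nu)=0$.

For regular $\mu$, choose $w$ and $V$ as in Lemma 3.2(b). The weight filtration and (6) give
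$$M_\mu\simeq\mathrm{pr}_\mu I(V\otimes e^{w\cdot0})=\mathrm{pr}_\mu(V\otimes M_{w\cdot0}).$$
This is a summand of a shift of $V$. So the objects $V\otimes e^\mu$ compactly generate $\mathcal Z$.

### 6.2 Splitting off $\mathcal V$

We use a derived form of Müger's factorization. Let $\mathcal Y$ be the $E_2$-centralizer of $\mathcal V_{\mathbb K}\to\mathcal Z$. Its underlying category is $\operatorname{Fun}_{\mathcal U}(\mathcal V_{\mathbb K},\mathcal Z)$, where $\mathcal U$ is the $E_2$-enveloping algebra of $\mathcal V_{\mathbb K}$. Evaluation is an $E_2$-functor $\mathcal V_{\mathbb K}\otimes\mathcal Y\to\mathcal Z$. See [HA, Theorem 5.3.1.30] and [BJSS, §2.1].

Since $\mathcal V_{\mathbb K}$ is invertible, the action $\mathcal U\to\operatorname{End}(\mathcal V_{\mathbb K})$ is an equivalence [BJSS, Theorem 1.4]. As a category $\mathcal V_{\mathbb K}\simeq\mathrm{Mod}_{\mathbb K}^{\oplus n}$, so $\mathcal U$ is a matrix algebra and $\mathcal V_{\mathbb K}$ is its standard module. Evaluation is therefore an equivalence:
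$$\mathcal V_{\mathbb K}\otimes\mathcal Y\simeq\mathcal Z.$$
In particular, $\mathcal Y\to\mathcal Z$ is fully faithful. By the universal property of the centralizer, (4) gives an $E_2$-functor $(\mathrm{Vec}_P)_{\mathbb K}\to\mathcal Y$.

By §6.1, $\mathcal Y$ is compactly generated by invertible objects $e^\mu$ indexed by $\mu\in A$. They are pairwise orthogonal, have endomorphisms $\mathbb K$, and have self-braiding $q(\mu)$.

### 6.3 Identifying the pointed factor

Let $\mathcal G$ be the $E_2$-group of objects of $\mathcal Y$ equivalent to some $e^\mu$. It has $\pi_0=A$ and $\pi_1=\mathbb C^\times$. Its higher homotopy groups are rational vector spaces. Its 1-truncation is the braided 2-group classified by $q$ [JS].

The form $q$ takes values in a finite subgroup $C\subset\mathbb C^\times$. Let $\mathcal G_0$ be the braided 2-group with $\pi_0=A$, $\pi_1=C$ and form $q$. It maps to $\tau_{\le1}\mathcal G$.

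The simply connected space $B^2\mathcal G_0$ has finite homotopy groups, so its reduced cohomology with coefficients in any rational vector space vanishes. Hence all obstructions to lifting $B^2\mathcal G_0\to\tau_{\le3}B^2\mathcal G$ up the Postnikov tower vanish. We obtain an $E_2$-map $\mathcal G_0\to\mathcal Y$.

Linearizing gives an $E_2$-functor $(\mathbb C\mathcal G_0)_{\mathbb K}\to\mathcal Y$. Its source is a product indexed by the characters of $C$. The functor factors through the factor of the tautological character, which is $\mathcal T(\mathfrak g,k)_{\mathbb K}$. The resulting functor matches compact generators and their Homs, so it is an equivalence. Thus
$$\mathcal Z\simeq(\mathcal V\boxtimes\mathcal T(\mathfrak g,k))_{\mathbb K}$$
as $E_2$-categories. In particular, $\mathcal C$ is separable.

### 6.4 Smoothness and invertibility

We verify the remaining hypothesis of Lemma 2.3. The block of $\chi_0$ is $\mathrm{Mod}_{\mathbb K}$, so $\mathrm{pr}_0I$ is left adjoint to $\iota$. Hence $\Pi\simeq F\,\mathrm{pr}_0I$ is a retract of $FI$.

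Put $X=(\Gamma\otimes\mathrm{id})(m^Re^{-2\rho})$. By (7),
$$\operatorname{Hom}(V\otimes e^\mu,X)\simeq\operatorname{Hom}(V^*\otimes e^{-\mu-2\rho},1)^\vee.$$
The involution $\mu\mapsto-\mu-2\rho$ preserves the singular weights. It also preserves $\widehat W\cdot0$, because $-\rho\in W\rho$. So $\operatorname{Hom}(-,X)$ is principal, and it is nonzero on $e^{-2\rho}$.

By Lemma 4.2(c), $X$ is a nonzero sum of shifts of $1$. Therefore a shift of $1\boxtimes1$ is a retract of
$$1\boxtimes X=(\Pi\otimes\Pi)(m^Re^{-2\rho}),$$
and hence of $(FI\otimes FI)(m^Re^{-2\rho})$. Lemma 2.3 applies to a suitable shift of $e^{-2\rho}$. It shows that $\mathcal C$ is smooth and is an invertible 1-morphism.

We already know that $\mathcal C$ is rigid, proper and separable. So it is a derived fusion category trivializing $\mathcal V\boxtimes\mathcal T(\mathfrak g,k)$. ∎

## 7. Proof of Theorem A

Let $\mathcal W_0\subset\mathcal W$ be the Galois-stable subgroup of trivializable classes from Lemma 2.2. Theorem B gives
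$$[\mathcal V(\mathfrak g,k)]+[\mathcal T(\mathfrak g,k)]\in\mathcal W_0.$$
It therefore suffices to show that $\mathcal W_0$ contains every pointed class. Taking $k=0$ shows that it contains $[\mathcal T(\mathfrak g,0)]$ for $\mathfrak g\ne E_8$.

We use the structure of the Witt group of finite metric groups [DMNO, §5.3]. It is the direct sum of subgroups $\mathcal W_{\rm pt}(p)$, one for each prime, consisting of classes of metric $p$-groups. For odd $p$, anisotropic metric $p$-groups have order at most $p^2$, and the forms on $\mathbb Z/p$ generate $\mathcal W_{\rm pt}(p)$. The group $\mathcal W_{\rm pt}(2)$ has order 16. The order of a metric group modulo squares and its normalized Gauss sum are multiplicative Witt invariants.

**Odd $p$.** The group underlying $\mathcal T(\mathfrak{sl}_p,0)$ has order $p^{p-1}\cdot p=p^p$, which is not a square. Its anisotropic representative is therefore a form on $\mathbb Z/p$. All nondegenerate forms $\exp(2\pi i\,ax^2/p)$ on $\mathbb Z/p$ are Galois conjugate. So $\mathcal W_{\rm pt}(p)\subset\mathcal W_0$.

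**$p=2$.** The category $\mathcal T(\mathfrak{sl}_2,0)$ has group $\mathbb Z/4$ and form $\exp(-\pi ix^2/4)$. Its normalized Gauss sum is $\exp(-\pi i/4)$. It thus generates a subgroup of order at least 8, all of whose classes are represented by groups of square order.

The group underlying $\mathcal T(\mathfrak{so}_{10},0)$ has order $8^5\cdot4=2^{17}$, so its class lies outside that subgroup. The two classes together generate $\mathcal W_{\rm pt}(2)$.

Hence $\mathcal W_{CS}\subset\mathcal W_0$, which proves Theorem A. ∎
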